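# Log-normal fluctuations and a law of the iterated logarithm for the periodic wind-tree model

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix $(a,b)\in(0,1)^2$ and centre an $a\times b$ rectangular obstacle at each point of $\mathbb Z^2$. Let $\phi^\theta_t$ be the billiard flow with initial direction $\theta$. Starting points $p$ are always assumed to have an infinite forward orbit. Put
$$\Delta(t)=(\Delta_1(t),\Delta_2(t))=\phi_t^\theta(p)-p,\qquad M_j(T)=\max_{t\le T}|\Delta_j(t)|,\qquad M(T)=\max_{t\le T}|\Delta(t)|.$$

### Previous work

Delecroix, Hubert and Lelièvre [DHL] proved that $\limsup \log|\Delta(T)|/\log T=2/3$ for all $(a,b)$, almost every $\theta$ and every $p$. Under the same hypotheses, Barazer [Ba] proved that $\frac1T\int_0^T|\Delta|\,dt=T^{2/3+o(1)}$. Other exponents occur in exceptional directions [CHLP].

Al-Saqban and Forni [AF] proved a central limit theorem for the Hodge norm under the Kontsevich–Zorich cocycle, with positive variance when the spectrum is simple; see also [AHF]. There the surface is random with respect to an invariant measure, so their theorem does not cover a prescribed non-Veech table.

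### New results

We determine the second-order term of the diffusion on **every** table.

**Theorem 1.** For every $(a,b)\in(0,1)^2$ there is a nonnegative quadratic form $\Sigma$ on $\mathbb R^2$ with the following properties. Let $\sigma_+$ and $\sigma_-$ be the maximum and minimum of $\Sigma(s,1-s)^{1/2}$ over $0\le s\le1$. Then $\sigma_+>\sqrt2/3$ and $\sigma_->0$.

**(A) Iterated logarithm.** For almost every $\theta$ and every $p$,
$$\limsup_{T\to\infty}\frac{\log|\Delta(T)|-\frac23\log T}{\sqrt{2\log T\,\log\log\log T}}=\sigma_+,\qquad \liminf_{T\to\infty}\frac{\log M(T)-\frac23\log T}{\sqrt{2\log T\,\log\log\log T}}=-\sigma_- .$$

**(B) Log-normal law.** Fix $p$, and let $\theta$ have any absolutely continuous law. Then
$$\left(\frac{\log M_j(T)-\frac23\log T}{\sqrt{\log T}}\right)_{j=1,2}\Longrightarrow\mathcal N(0,\Sigma).$$
The same holds with $|\Delta_j(s)|$ in place of $M_j(T)$, where $s$ is uniform in $[0,T]$ and independent of $\theta$.

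**(C) A true limit.** For almost every $\theta$ and every $\varepsilon\in(0,2/3)$ there is $\delta>0$ such that, for all large $T$, all $p$ and $j=1,2$,
$$\operatorname{Leb}\{t\le T:\ |\Delta_j(t)|\le T^{2/3-\varepsilon}\}\le T^{1-\delta}.$$
Consequently $\log|\Delta(t)|/\log t\to2/3$ outside a set of times of density zero.

By (A), $M(T)$ is bounded neither above nor below by any expression $cT^{2/3}(\log T)^k$. The exceptional times in (C) cannot be removed, because the flow is recurrent [AH].

**Theorem 2.** Let $\mu$ be the invariant measure defined in §2, and $\Phi_j$ the explicit function defined in (2).

1. We have $\Sigma_{jj}=\frac29+\int|D\Phi_j|^2\,d\mu>\frac29$, where $D$ is the gradient along Teichmüller discs.
2. The form $\Sigma$ is the same for all $(a,b)$ outside the countable set of Veech parameters.
3. The form $\Sigma$ is degenerate if and only if $a=b=\frac12$. In that case its kernel is spanned by $(1,-1)$.

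So trajectories are very elongated on every table except one: $\log(M_1/M_2)/\sqrt{\log T}$ has a nondegenerate Gaussian limit. The table $a=b=\frac12$ was already known to be special, since its two monodromy representations are conjugate ([Pa, §2.3.2]; see [CHLP]).

### Method

The proof in [AF] solves a Poisson equation along Teichmüller discs, using exponential mixing. Here we have an explicit solution $\Phi_j$ with bounded gradient, valid on every disc. This is a pointwise form of the constancy of Lyapunov exponents in [EKZ]. It produces a Bloch function, to which Makarov's martingale method [Ma] applies. We then show that this function determines $\log M_j(T)$ up to $O(\log\log T)$, uniformly in $p$.

Constants $c,C>0$ may depend on $(a,b)$ and may change from line to line.

## 2. Setting and quoted results

The following construction is that of [DHL, DZ]. Let $X$ consist of the pairs $(x,\epsilon)$, with $x$ in the table modulo $\mathbb Z^2$ and $\epsilon\in\{\pm1\}^2$. Identify $\epsilon_1$ with $-\epsilon_1$ on vertical walls, and $\epsilon_2$ with $-\epsilon_2$ on horizontal walls.

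The form $\omega=\epsilon_1dx_1+i\epsilon_2dx_2$ makes $X$ a translation surface of area less than $4$, with four cone points of angle $6\pi$. Billiard orbits become straight lines, and $\Delta_j$ is the integral along the orbit of the closed form $dx_j$. Put $f_j=[dx_j]\ne0$.

Let $\rho_j$ change the signs of $x_j$ and $\epsilon_j$, and let $\iota(x,\epsilon)=(x,-\epsilon)$. The quotient $S=X/\langle\rho_1,\rho_2,\iota\rangle$ is a flat sphere. It is the double of the L-shaped polygon $Q$ with successive vertices
$$O=(\tfrac a2,\tfrac b2),\quad P_1=(\tfrac a2,0),\quad P_3=(\tfrac12,0),\quad P_4=(\tfrac12,\tfrac12),\quad P_5=(0,\tfrac12),\quad P_2=(0,\tfrac b2).$$
Its quadratic differential has a simple zero at $O$ and simple poles at the $P_i$. The surface $X$ is an unramified cover of the orientation cover $X/\langle\rho_1,\rho_2\rangle\in\mathcal H(2)$ of $S$.

The form $dx_j$ descends to $X/\langle\rho_{3-j},\iota\rangle$. Inspecting fixed points shows that this quotient is the double cover of $S$ branched at the four points $P_i$, $i\ne j$. It is a torus.

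Let $\mathcal Q$ be the space of flat spheres with one simple zero, five labelled simple poles, and the same area as $S$. It is a connected finite cover of a level set of area in $\mathcal H(2)$. For $Y\in\mathcal Q$ we use this notation:

- $E_j(Y)$ is the double cover of $Y$ branched at the $P_i$, $i\ne j$.
- $V_j=H^1(E_j(Y),\mathbb R)$ carries the Hodge norm. Its elements are defined up to a common sign.
- $\ell(Y)$ is the minimum of $1$ and the length of the shortest saddle connection on the orientation cover of $Y$.

Rotate so that direction $\theta$ is vertical, and apply $g_t=\operatorname{diag}(e^t,e^{-t})$. Call the resulting surfaces $X_t$ and $S_t$, and put $\ell(t)=\ell(S_t)$. The function $\log\ell(t)$ is $1$-Lipschitz. The symbols $\mathbb P$ and $\mathbb E$ refer to uniform $\theta\in[0,\pi)$; the involution $\iota$ identifies $\theta$ with $\theta+\pi$.

We use four known results.

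**(T1) Non-divergence** [EM, Theorem 5.2]. For every initial surface, $\sup_{t\ge0}\mathbb E\,\ell(t)^{-1}<\infty$. By Borel–Cantelli, $\log\ell(t)=O(\log t)$ almost surely.

**(T2) Equidistribution** [Mc, CE]. Let $\mathcal M$ be the $\mathrm{SL}_2(\mathbb R)$-orbit of $S$ if this orbit is closed, and $\mathcal M=\mathcal Q$ otherwise. The first case, the Veech case, occurs for countably many $(a,b)$; see [DHL]. Let $\mu$ be the Haar or Masur–Veech probability measure on $\mathcal M$, respectively. For almost every $\theta$, the ray $(S_t)_{t\ge0}$ equidistributes to $\mu$.

The labels cause no difficulty here. Any limit measure is $g_t$-invariant and has the correct projection to $\mathcal H(2)$. It is therefore absolutely continuous with respect to the ergodic measure $\mu$, and so equals $\mu$.

**(T3) Bloch martingales** [Ma]; see also [Iv]. Let $u$ be harmonic in the unit disc $\mathbb D$, with $(1-|z|^2)|\nabla u|$ bounded. There is a dyadic martingale $Z_n$ on the circle, with bounded increments, such that $|Z_n(\zeta)-u((1-2^{-n})\zeta)|\le C$.

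**(T4) Martingale limit theorems** [HH, Corollary 3.1], [St]. Suppose a martingale $Z_n$ has bounded increments and conditional variance $(\sigma^2+o(1))n$ almost surely, with $\sigma$ constant. Then $Z_n/\sqrt n\Rightarrow\mathcal N(0,\sigma^2)$. If $\sigma>0$, then $\limsup Z_n/\sqrt{2n\log\log n}=\sigma$ almost surely.

## 3. A Bloch function

Every $Y\in\mathcal Q$ has a coordinate $\xi$ in which $O=\infty$ and the quadratic differential is
$$q=\frac{d\xi^2}{\Pi(\xi)},\qquad \Pi(\xi)=\prod_{i=1}^5(\xi-e_i).\tag{1}$$
Using Lebesgue measure on $\mathbb C$, define
$$I=\int_{\mathbb C}\frac1{|\Pi|},\qquad I_j=\int_{\mathbb C}\frac{|\xi-e_j|}{|\Pi|},\qquad \Phi_j=\tfrac12\log I_j-\tfrac13\log I.\tag{2}$$
Here $I$ is the area of $Y$. The number $2I_j$ is the area of $E_j(Y)$ for the holomorphic form
$$\eta_j=\sqrt{(\xi-e_j)/\Pi(\xi)}\;d\xi.$$
Multiplying all roots by $\lambda$ multiplies $I$ by $|\lambda|^{-3}$ and $I_j$ by $|\lambda|^{-2}$. Thus $\Phi_j$ is a smooth function of the roots, invariant under affine changes of $\xi$.

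**Lemma 3.** Uniformly for $Y\in\mathcal Q$ and $g$ in a compact subset of $\mathrm{SL}_2(\mathbb R)$,
$$|\Phi_j(gY)-\Phi_j(Y)|\le C,\qquad |\Phi_j(Y)|\le C+C\log(1/\ell(Y)).$$

*Proof.* Normalise $I=1$ and $e_j=0$. Let $0=d_1<d_2\le\dots\le d_5$ be the moduli of the roots, and put
$$\psi(r)=r\prod_i\max(r,d_i)^{-1/2}.$$
For $s\ge r\ge cd_3$, with constants depending on $c$, we have
$$C^{-1}(r/s)^{3/2}\le\psi(s)/\psi(r)\le C(r/s)^{1/2}.\tag{3}$$

For such $r$, the flat distance from $\infty$ to $\{|\xi|\le r\}$ is $\asymp\int_r^\infty\psi(s)\,ds/s\asymp\psi(r)$. The lower bound follows from $|\Pi(\xi)|\le32\prod\max(|\xi|,d_i)$. For the upper bound, integrate along a ray that makes an angle at least $\pi/4$ with each nonzero root.

Use primes for the quantities attached to $gY$. The affine map $F:Y\to gY$ preserves flat area and is uniformly bi-Lipschitz for the flat metrics. In our coordinates it is a uniformly quasiconformal map of $\mathbb C$ fixing $0$, hence uniformly quasisymmetric. It follows that:

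- the image of the disc of radius $|\xi|$ lies between two discs of radii $\asymp|F\xi|$;
- $|F\xi|\asymp d_k'$ whenever $|\xi|\asymp d_k$.

Therefore $\psi(|\xi|)\asymp\psi'(|F\xi|)$ for $|\xi|\ge d_3/2$. Now
$$\psi(d_5)=d_5^{-3/2},\qquad\psi(d_4)=d_4^{-1}d_5^{-1/2},\qquad\psi(d_3)=(d_3d_4d_5)^{-1/2}.$$
We obtain $d_k'\asymp d_k$ successively for $k=5,4,3$. Hence $\psi'\asymp\psi$ on $[cd_3,\infty)$, and (3) gives
$$|F\xi|\asymp|\xi|\qquad\text{for }|\xi|\ge d_3/2.$$

The disc $|\xi|<d_3/2$ contributes at most $C/(d_4d_5)$ to $I_j$. The annulus $d_3/2\le|\xi|\le d_3$ contributes at least $c/(d_4d_5)$. Writing $dA$ for flat area, we get
$$I_j\le C\int_{|\xi|\ge d_3/2}|\xi|\,dA\le C\int|F\xi|\,dA=CI_j'.$$
By symmetry $I_j\asymp I_j'$. This proves the first bound.

For the second, $I=1$ forces $d_5\ge c$, and we have $cd_5^{-2}\le I_j\le2d_5+Cd_5^{-2}$. Some straight line separates the roots and stays at distance at least $d_5/8$ from all of them. It is a loop through $O$ of flat length at most $Cd_5^{-3/2}$. It cannot lie in the ball of radius $\ell(Y)/2$ about $O$, because that ball is a disc without poles. Thus $d_5\le C\ell(Y)^{-2/3}$, and the second bound follows. ∎

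For $z\in\mathbb D$, let $Y_z$ be obtained from $Y$ by composing the flat charts with $w\mapsto w+z\bar w$. Up to scale, $g_tY=Y_{\tanh t}$. We give $\mathbb D$ the metric $|dz|/(1-|z|^2)$. For a real function $F$ on this disc, put $DF=2\partial_zF|_{z=0}$.

Let $\kappa_j:\mathbb D\to\mathbb D$ be the holomorphic period map of $E_j(Y_z)$ in the disc model, normalised by $\kappa_j(0)=0$. On a torus of period $\tau$, the squared Hodge norm is $|m+n\tau|^2/\operatorname{Im}\tau$. In the disc model this reads
$$\|f\|_z^2=\|f\|_0^2\,\frac{|\zeta_f-\kappa_j(z)|^2}{1-|\kappa_j(z)|^2},\tag{4}$$
where $[f]\mapsto\zeta_f$ identifies the projective line of $V_j$ with the unit circle. By the Schwarz–Pick lemma, $\log\|f\|_z$ is $1$-Lipschitz.

**Proposition 4.** For every $Y\in\mathcal Q$ and every nonzero $f\in V_j$,
$$\log\|f\|_z=u(z)-\tfrac13\log(1-|z|^2)-\Phi_j(Y_z),\tag{5}$$
where $u$ is harmonic and $(1-|z|^2)|\nabla u|\le C$.

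*Proof.* By the Ahlfors–Bers theorem, $q_z=k(z)\,d\xi^2/\Pi_z$ with roots holomorphic in $z$. The periods $w+z\bar w$ of $\sqrt{q_z}$ are holomorphic, so $k$ is holomorphic and nonvanishing. Rescaling $\xi$ by a cube root of $k$ gives the form (1), still with holomorphic roots.

Let $A(z)$ be the period of $\eta_j$ over the real cycle dual to $f$. It is holomorphic. It does not vanish, because the two basic periods of a torus are independent over $\mathbb R$. Moreover
$$\|f\|_z=|A(z)|/\sqrt{2I_j(Y_z)},\qquad I(Y_z)=(1-|z|^2)I(Y).$$
This gives (5) with $u=\log|A|+\text{const}$.

By (4) and Lemma 3, the other three terms in (5) have uniformly bounded oscillation on hyperbolic unit balls. So does $u$. The gradient estimate for harmonic functions completes the proof. ∎

Apply this to $Y=S$ and $f=f_j$, and call the resulting function $u_j$. Up to rotation and scale, $S_t$ corresponds to $z=-e^{2i\theta}\tanh t$. Write
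$$u(t)=(u_1,u_2)(-e^{2i\theta}\tanh t),\qquad h_j(t)=\tfrac23t+u_j(t).$$
These functions are uniformly Lipschitz in $t$, and
$$\log\|f_j\|_{S_t}=h_j(t)-\Phi_j(S_t)+O(1).\tag{6}$$

Put $t_n=\frac n2\log2$. By (T3), there is an $\mathbb R^2$-valued dyadic martingale $Z_n$, with bounded increments, such that $|Z_n-u(t_n)|\le C$. Azuma's inequality gives
$$\mathbb P\big(|u(s)-u(t)|>R\big)\le C\exp\Big(-\frac{cR^2}{1+|s-t|}\Big).\tag{7}$$
In particular $u(t)=o(t)$ almost surely.

By (T1) and Lemma 3, it follows that $t^{-1}\log\|f_j\|_{S_t}\to2/3$ almost surely. The same argument applies to every $Y$ and $f$. Hence the Lyapunov exponents of $V_j$ for $\mu$ are $\pm2/3$, as in [DHL].

## 4. Limit theorems for $u$

Let $\widehat{\mathcal M}$ be the bundle over $\mathcal M$ whose fibre consists of a line in $V_1$ and a line in $V_2$. Let $\hat\mu$ be the lift of $\mu$ given by the two unstable Oseledets lines. Put $\hat S_t=(S_t,[f_1],[f_2])$.

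**Lemma 5.** For almost every $\theta$, the ray $\hat S_t$ equidistributes to $\hat\mu$.

*Proof.* The fibres are compact. By (T2), any limit $\nu$ of the empirical measures is therefore an invariant probability measure over $\mu$.

Consider the bounded continuous function $\log(\|f\|_{g_1Y}/\|f\|_Y)$, where $f$ spans the $j$-th line. Its $\nu$-integral is the growth rate $2/3$ of $f_j$. Its Birkhoff averages are at most the top exponent $2/3$. They therefore equal $2/3$ almost everywhere, in both time directions. So the line is almost surely contracted in the past, and is the unstable line. ∎

Define bounded continuous functions on $\widehat{\mathcal M}$ by
$$G_j=D\log\|f\|+D\Phi_j-\tfrac23,$$
where again $f$ spans the $j$-th line. By (5), the hyperbolic gradient of $u_j$ at time $t$, in the frame given by the ray, is $G_j(\hat S_t)+\frac23(1-\tanh t)$. In particular
$$u_j'(t)=\operatorname{Re}G_j(\hat S_t)+O(e^{-2t}).\tag{8}$$
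We define
$$\Sigma(v)=\int|v_1G_1+v_2G_2|^2\,d\hat\mu.\tag{9}$$

**Lemma 6.** Fix $v\in\mathbb R^2$. Put $b_n=v\cdot(Z_n-Z_{n-1})$ and $B_N=\sum_{n\le N}b_n^2$. Then $B_N/t_N\to\Sigma(v)$ almost surely.

*Proof.* **Existence of a constant limit.** For each $i\ge1$, the products $b_nb_{n+i}$ are bounded martingale differences, so their averages tend to $0$ almost surely. Hence, for fixed $k$,
$$\frac1N\sum_{n<N}\big(v\cdot(Z_{n+k}-Z_n)\big)^2=k\,\frac{B_N}N+o(1).\tag{10}$$
For $s\in[t_n,t_{n+1}]$ we have $Z_{n+k}-Z_n=u(s+t_k)-u(s)+O(1)$, uniformly in $k$.

By (8) and Lemma 5, the time average of $(v\cdot(u(s+t_k)-u(s)))^2$ converges almost surely to a constant $W_k$. The triangle inequality in $L^2$ gives
$$\limsup_{N\to\infty}\left|\sqrt{B_N/N}-\sqrt{W_k/k}\right|\le C/\sqrt k.$$
Letting $k\to\infty$, we see that $B_N/t_N$ converges almost surely to a constant. By bounded convergence and orthogonality of the increments, this constant is $\lim t^{-1}\mathbb E(v\cdot u(t))^2$.

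**Value of the limit.** Let $\mathcal G(s)$ be the norm of the hyperbolic gradient of $v\cdot u$ at time $s$. Green's formula gives
$$\mathbb E(v\cdot u(t))^2-(v\cdot u(0))^2=\int_0^t\mathbb E\,\mathcal G(s)^2\;\frac{2\tanh s}{1-\tanh^2s}\log\frac{\tanh t}{\tanh s}\,ds.$$
The weight multiplying $\mathbb E\,\mathcal G(s)^2$ lies in $[0,1]$. It tends to $1$ when $s$ and $t-s$ both tend to infinity. By Lemma 5 and bounded convergence, the integral is $(\Sigma(v)+o(1))t$. ∎

**Proposition 7.** For every absolutely continuous law of $\theta$, we have $u(t)/\sqrt t\Rightarrow\mathcal N(0,\Sigma)$.

For almost every $\theta$, the function $u(t)/\sqrt{2t\log\log t}$ is bounded as $t\to\infty$. Its cluster set lies in the ellipse $\mathcal E=\Sigma^{1/2}(\overline{\mathbb D})$ and contains all extreme points of $\mathcal E$.

*Proof.* For a dyadic martingale, $b_n^2$ is predictable, so $B_N$ is the conditional variance. Thus (T4) applies to every $v\cdot Z_n$. It also applies after conditioning on a dyadic arc. Approximating a density in $L^1$ by dyadic step functions proves the first assertion.

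We show in §5.1 that $\Sigma_{11},\Sigma_{22}>0$. Apply the iterated logarithm law to a countable dense set of $v$ with $\Sigma(v)>0$, including the coordinate vectors and their negatives. This gives boundedness, and shows that the cluster set has support function $\sqrt{\Sigma(v)}$. Its convex hull is therefore $\mathcal E$. ∎

## 5. The covariance: proof of Theorem 2

Part 2 follows from (9) and (T2), since (9) is unchanged by rescaling the area.

### 5.1 An exact formula

For $Y\in\mathcal M$, define a bounded holomorphic function on $\mathbb D$ by
$$H_j^Y(\zeta)=\overline{\kappa_j'(0)}\,\kappa_j(\zeta)-\tfrac23\zeta-\overline{D\Phi_j(Y)}.$$

For $|\zeta|=1$, let $Y^\zeta$ be the rotation of $Y$ whose disc is $z\mapsto Y_{\zeta z}$. Passing from $Y$ to $Y^\zeta$ multiplies $D$ by $\zeta$.

If $f$ spans the unstable line at $Y^\zeta$, then $\|f\|_{-r\zeta}\to0$ as $r\to1$. By (4), $\zeta_f$ is then the radial limit $\kappa_j(-\zeta)$. In particular, for $\mu$-almost every $Y$ we have $|\kappa_j|=1$ almost everywhere on the circle.

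Formula (4) also gives $D\log\|f\|=-\kappa_j'(0)\overline{\zeta_f}$ at $Y$. Hence, at $Y^\zeta$ with its unstable lines,
$$\zeta\,\overline{G_j}=-H_j^Y(-\zeta).\tag{11}$$
Since $\mu$ is rotation invariant, we obtain, with the Hardy space norm,
$$\Sigma(v)=\int\|v_1H_1^Y+v_2H_2^Y\|_{H^2}^2\,d\mu(Y).\tag{12}$$

By (11), the mean of $\overline{G_j}$ over $\zeta$ is $|\kappa_j'(0)|^2-\frac23$. On the other hand, $\int\operatorname{Re}G_j\,d\hat\mu=\lim u_j(t)/t=0$. Thus $\int|\kappa_j'(0)|^2d\mu=\frac23$. Expanding the norm gives
$$\|H_j^Y\|_{H^2}^2=|\kappa_j'(0)|^2-\tfrac43|\kappa_j'(0)|^2+\tfrac49+|D\Phi_j|^2.$$
Integrating, we find
$$\Sigma_{jj}=\tfrac29+\int|D\Phi_j|^2d\mu.$$
We show next that $\Phi_j$ is unbounded on the disc of $S$. Since the orbit of $S$ lies in the support of $\mu$, the last integral is positive. This proves part 1.

### 5.2 Two degenerations

Up to scale, the real diameter of the disc of $S$ consists of the doubles of the polygons $Q_\lambda$, obtained by stretching $Q$ vertically by a factor $\lambda>0$. Each double is a union of two horizontal cylinders:

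- the lower one has circumference $1-a$ and height $\lambda b/2$;
- the upper one has circumference $1$ and height $\lambda(1-b)/2$.

Normalise $e_1=0$ and $e_2=1$. Then $0<e_3<e_4<e_5<1$, and $q=k\,d\xi^2/\Pi$ for some $k=k(\lambda)$.

Let $\lambda\to\infty$. The moduli of both cylinders tend to infinity, so
$$e_3/e_4\to0,\qquad (e_5-e_4)/\min(e_4,1-e_5)\to0.$$
Integrate $|q|^{1/2}$ over $[0,e_3]$ and over $[e_4,e_5]$. This gives
$$1-a\sim\frac{2\pi|k|^{1/2}}{e_4},\qquad 1\sim\frac{2\pi|k|^{1/2}}{e_4\sqrt{1-e_4}}.$$
Hence $e_4,e_5\to\alpha:=a(2-a)$, and $|k|$ has a positive finite limit.

Now $\int1/|\Pi|\to\infty$, while $(1+|\xi|)/|\Pi|$ has bounded integral outside any fixed neighbourhood of $\{0,\alpha\}$. The normalised area measure $\nu_\lambda$ therefore concentrates at these two points, and so does its first moment.

The horizontal saddle connections through $O$ have bounded length, so they avoid small fixed discs about $0$ and $\alpha$. The two masses are thus the area fractions of the two cylinders. In particular the mass at $\alpha$ is $(1-b)/(1-ab)$. Consequently
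$$\int|\xi|\,d\nu_\lambda\to m_+:=\frac{a(2-a)(1-b)}{1-ab}\in(0,1),\qquad\int|\xi-1|\,d\nu_\lambda\to1-m_+.$$
Since $\Phi_j=\frac12\log\int|\xi-e_j|\,d\nu_\lambda+\frac16\log\int1/|\Pi|$, we conclude that
$$\Phi_1,\Phi_2\to\infty,\qquad e^{2(\Phi_1-\Phi_2)}\to\frac{m_+}{1-m_+}\qquad(\lambda\to\infty).\tag{13}$$
Exchanging the axes gives
$$e^{2(\Phi_1-\Phi_2)}\to\frac{1-m_-}{m_-}\quad(\lambda\to0),\qquad m_-:=\frac{b(2-b)(1-a)}{1-ab}.\tag{14}$$

Next, regard $Q_\lambda$ as a quadrilateral with vertices $P_i$, $i\ne j$. Let $R_j(\lambda)$ be the extremal distance from the side $P_4P_5$ to the opposite side. The torus $E_j$ is rectangular, with period $iR_j(\lambda)$. The moduli of long rectangles in series add, up to a bounded error from the junction at $O$. Thus, as $\lambda\to\infty$,
$$R_1(\lambda)\sim\lambda(1-b),\qquad R_2(\lambda)\sim\lambda\Big(1-b+\frac b{1-a}\Big),$$
$$\frac1{R_1(1/\lambda)}\sim\lambda\Big(1-a+\frac a{1-b}\Big),\qquad \frac1{R_2(1/\lambda)}\sim\lambda(1-a).\tag{15}$$

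### 5.3 Degeneracy forces $a=b=\frac12$

Suppose $\Sigma(v)=0$ with $v\ne0$. By (12) and continuity of the Taylor coefficients, $v_1H_1^Y+v_2H_2^Y\equiv0$ for every $Y\in\mathcal M$.

The constant coefficient shows that $v_1\Phi_1+v_2\Phi_2$ is constant on the disc of $S$. By (13), $v_1+v_2=0$. Comparing (13) with (14) now gives $m_++m_-=1$. But
$$(1-ab)(m_++m_--1)=(a+b-1)(1-a)(1-b),$$
so $a+b=1$.

We also have $\overline{\kappa_1'(0)}\kappa_1=\overline{\kappa_2'(0)}\kappa_2$ at every base point. By (15) the period maps are not constant, so we may choose a base point in the disc of $S$ with $\kappa_1'(0)\ne0$. Differentiating gives $|\kappa_1'(0)|=|\kappa_2'(0)|$, so $\kappa_2$ is a rotation of $\kappa_1$.

The two period maps thus differ by a hyperbolic isometry. For large $\lambda$ this implies
$$R_1(\lambda)/R_1(1/\lambda)=R_2(\lambda)/R_2(1/\lambda).$$
By (15), $(1-a)(1-b)+a=(1-a)(1-b)+b$. Therefore $a=b=\frac12$.

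### 5.4 The table $a=b=\frac12$

Here $Q$ consists of three squares. Folding them onto one square maps each $S_z$ holomorphically, with degree three, to a pillowcase. This map has the following properties:

- it is totally ramified at $O$;
- it has two other critical values, whose simple preimages are $P_1$ and $P_2$;
- the points $P_3,P_4,P_5$ form one fibre.

After affine changes of coordinate, the map is $4\xi^3-3\xi$, and
$$\Pi=\tfrac14(\xi^2-1)(4\xi^3-3\xi-y).$$
Here $y=y(z)\ne\pm1$ is holomorphic and nonconstant.

Substitute $\xi=\cos(\varphi/3)$. Up to a common factor depending on $z$, and up to constants, the forms $\eta_1,\eta_2$ become
$$\cos(\varphi/6)\,\mathcal K\,d\varphi\quad\text{and}\quad\sin(\varphi/6)\,\mathcal K\,d\varphi,\qquad \mathcal K=(\cos\varphi-y)^{-1/2}.$$
Direct differentiation gives
$$\big((1-y^2)\partial_y^2-2y\partial_y-\tfrac14\big)\mathcal K=\partial_\varphi^2\mathcal K.$$
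Integrate by parts over closed cycles. The periods of both forms then satisfy the same Legendre equation,
$$(1-y^2)A''-2yA'-\tfrac29A=0.$$

The two basic periods of $\eta_1$ span its solution space, because their ratio is not constant. Hence $u_2-u_1$ is the logarithm of the modulus of a nonzero fractional linear function of $\kappa_1$. By the theorems of Fatou and F. and M. Riesz, it has a finite radial limit almost everywhere. By (T4) and Lemma 6, this forces $\Sigma(1,-1)=0$. Theorem 2 is proved. ∎

## 6. From $u$ to individual trajectories

### 6.1 A flat norm

Since $X_t$ is an unramified cover of the orientation cover of $S_t$, its saddle connections and essential closed curves have length at least $\ell(t)$. Packing balls along a minimising path gives $\operatorname{diam}X_t\le C/\ell(t)$.

Define
$$N_j(t)=\sup_{\beta}\frac{|f_j(\beta)|}{\operatorname{length}_{X_t}(\beta)},$$
where $\beta$ runs over closed curves. We claim that
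$$c\|f_j\|\le N_j(t)\le C\ell(t)^{-1}\|f_j\|.$$
The Hodge norms on $X_t$ and on $E_j(S_t)$ differ only by a constant factor, so either may be used here.

For the first inequality, consider on the universal cover the function
$$x\mapsto\inf_{\beta\in\pi_1}\big(f_j(\beta)+N_j(t)\,d(x,\beta x_0)\big).$$
It is $N_j(t)$-Lipschitz and its differential represents $f_j$. The harmonic representative has no larger $L^2$ norm.

For the second, cut an essential curve into pieces of length at most $\ell(t)/100$. On each piece, a primitive of the harmonic representative oscillates by at most $C\|f_j\|$. This is the scale-invariant interior estimate in a flat disc or cone of radius $\asymp\ell(t)$.

Together with (6) and Lemma 3, the claim yields a constant $C_0>0$ such that
$$C^{-1}\ell(t)^{C_0}e^{h_j(t)}\le N_j(t)\le C\ell(t)^{-C_0}e^{h_j(t)}.\tag{16}$$

### 6.2 Good scales

Put $\varepsilon_0=1/(6C_0+12)$. Let $K(t)$ be the least $K\in[2,\infty]$ such that, for all $s\ge0$,
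$$\ell(s)^{-1}\le Ke^{\varepsilon_0|s-t|},\qquad e^{|u(s)-u(t)|}\le Ke^{\varepsilon_0|s-t|}.$$
When it is finite, $\log K(t)$ is uniformly Lipschitz in $t$.

**Lemma 8.**

1. We have $\mathbb P(K(t)>K)\le CK^{-c}$, uniformly in $t$. Hence almost surely $K(t)\le t^C$ for all large $t$.
2. For almost every $\theta$, the upper density of $\{t:K(t)>K\}$ tends to $0$ as $K\to\infty$.

*Proof.* For part 1, the Lipschitz bounds allow us to restrict to integer $s$. Sum the bounds from (T1) and (7) over these $s$, and then apply Borel–Cantelli.

For part 2, put
$$F_m(s)=\mathbf 1_{\{\ell(s)<1/m\}}+|u(s+m)-u(s)|/m.$$
By (T2) and (10), its upper time average $\beta_m$ is at most $\mu(\ell\le1/m)+C/\sqrt m$. This tends to $0$.

Suppose all averages of $F_m$ over intervals with endpoint $t$ are at most $\varepsilon_0$. Then $\ell(t)\ge1/m$. As $\log\ell$ is $1$-Lipschitz, it follows that $\ell(s)^{-1}\le me^{\varepsilon_0|s-t|}$. Also, $m^{-1}\int_s^{s+m}u$ is within $Cm$ of $u(s)$, and its derivative has norm at most $F_m(s)$. Thus $K(t)\le e^{Cm}$.

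It remains to bound the set of $t\le T$ for which some average exceeds $\varepsilon_0$. For large $m$ and $T$, intervals $[t,s]$ with $s\ge2T$ have average at most $2\beta_m+o(1)<\varepsilon_0$. For the other intervals, the Hardy–Littlewood maximal inequality bounds the measure of that set by $C\beta_mT+o(T)$. ∎

### 6.3 Deterministic estimates

Discard the countably many directions of saddle connections. In the other directions the flow on $X$ is minimal. For an orbit segment $\gamma$, let $|\gamma|$ be its length in $X$. Let $\operatorname{osc}_j\gamma$ be the maximum of $|\int dx_j|$ over its subsegments.

**Proposition 9.** There is $C_1$ such that, for every $t\ge0$ and with $K=K(t)<\infty$:

(a) if $0\le s\le t$ and $|\gamma|\le e^s$, then $\operatorname{osc}_j\gamma\le K^{C_1}e^{h_j(t)-(t-s)/2}$;

(b) if $|\gamma|\ge K^{C_1}e^t$, then $1+\operatorname{osc}_j\gamma\ge K^{-C_1}e^{h_j(t)}$.

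*Proof of (a).* This is a version of the multiscale decomposition of Zorich and Forni [Zo, Fo]. It suffices to bound $|\int_\gamma dx_j|$.

For $r=s,s-1,\dots,s-\lfloor s\rfloor$, let $\gamma_r$ be a shortest path in $X_r$ joining the endpoints of $\gamma$. The closed curve $\gamma-\gamma_s$ has length at most $C/\ell(s)$ in $X_s$. The closed curve $\gamma_r-\gamma_{r-1}$ has length at most $C/\ell(r)$ in $X_r$. The last path contributes $O(1)$, which is absorbed by the last term of the sum below. By (16),
$$\Big|\int_\gamma dx_j\Big|\le C\sum_r\ell(r)^{-C_0-1}e^{h_j(r)}\le CK^{C_0+2}e^{h_j(t)}\sum_re^{-(t-r)/2}.$$
Since $K\ge2$, constants can be absorbed into powers of $K$.

*Proof of (b).* Lengths are measured in $X_t$ unless stated otherwise.

**Step 1: every vertical orbit segment of length at least $K^C$ meets every nonsingular horizontal segment $J$ of length $1/(1000K)$.**

The first return map to $J$ decomposes $X_t$ into boundedly many rectangles, of heights $y_1\le\dots\le y_n$. We must show that $y_n\le K^C$. Some rectangle, of index $i_0$, has width at least $c/K$. Its height is then at most $CK$.

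For $i_0\le i<n$, put $y=\max(1,y_i)$ and $y'=y_{i+1}$. Since $n$ is bounded, it suffices to prove $y'\le(Ky)^{C_2}$ for a large constant $C_2$. Suppose this fails.

Let $W$ be the union of the first $i$ closed rectangles. The vertical part of $\partial W$ has length at most $Cy$. The horizontal part lies in the sides of the taller rectangles, so it has length at most $C/y'$.

Choose $s$ with $e^{2s}=yy'$. In $X_{t+s}$, if $C_2$ is large enough,
$$\operatorname{length}(\partial W)\le C\sqrt{y/y'}<\tfrac1{100}K^{-1}(yy')^{-\varepsilon_0/2}\le\tfrac1{100}\ell(t+s).$$
Each component of the graph $\partial W$ therefore lies in an embedded disc of radius $\ell(t+s)/100$. Fill in the regions that it encloses in this disc. The filled sets are nested or disjoint, and the complement of their union is connected. So all components of $X_{t+s}\setminus\partial W$ but one have diameter at most $\ell(t+s)/50$.

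However, the interior of $W$ contains a horizontal segment of length $ce^s/K\ge1$. The complement of $W$ contains a vertical segment of length $\frac12\sqrt{y'/y}\ge1$. These segments lie in different components. Each has diameter at least $\ell(t+s)/2$, because geodesics of that length are minimising. This is a contradiction.

**Step 2: approximation by staircases.**

Let $\beta$ be an essential closed curve. Its length is at least $1/K$. Push it out of the balls of radius $1/(4K)$ about the cone points; this multiplies its length by at most $C$. Choose $n\le CK\operatorname{length}(\beta)$ points along it, at successive distances at most $1/(100K)$.

Apply Step 1 to $\gamma$ with a unit length removed from each end. It lets us move each chosen point horizontally onto this shortened segment, by at most $1/(1000K)$.

Consecutive points lie in a common Euclidean disc. Join them there by a vertical segment followed by a horizontal one. The resulting closed curve is homotopic to $\beta$. Its vertical segments lie in $\gamma$, and its horizontal segments have length at most $1$ in $X$. Therefore
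$$|f_j(\beta)|\le n(1+\operatorname{osc}_j\gamma).$$
So $N_j(t)\le CK(1+\operatorname{osc}_j\gamma)$, and (16) gives (b). ∎

**Corollary 10.** For almost every $\theta$, uniformly in $p$,
$$\log M_j(T)=\tfrac23\log T+u_j(\log T)+O(\log\log T).$$

*Proof.* Put $t=\log T$, and use $K(t)\le t^C$. The upper bound is Proposition 9(a).

For the lower bound, apply Proposition 9(b) at time $t'=t-C'\log t$, with $C'$ large enough that $K(t')^{C_1}e^{t'}\le T$. The oscillation up to time $T$ is at most $2M_j(T)$. Finally, $h_j(t')=h_j(t)+O(\log t)$, and $h_j(t)\sim2t/3$, so the additive $1$ is negligible. ∎

### 6.4 Small displacements are rare

Barazer [Ba] used the upper bound to show that a large excursion persists for some time. We iterate this idea over many scales.

**Lemma 11.** For every $K_*\ge2$ there are $\Lambda>0$ and $\beta_*\in(0,1)$ with the following property. Let $R\ge1$. Let $s_1>\dots>s_n$ be $\Lambda$-separated points of $[\Lambda,\log T-\Lambda]$ such that
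$$K(s_i)\le K_*,\qquad h_j(s_i)\ge\log R+\Lambda.$$
Then, for every $p$,
$$\operatorname{Leb}\{s\le T:|\Delta_j(s)|\le R\}\le(1-\beta_*)^nT.$$

*Proof.* Put
$$B=K_*^{C_1},\qquad r=2\log(6B^2),\qquad\Lambda=r+\log(7B),\qquad\beta_*=e^{-r}/(6B).$$
Call a time *bad* if $|\Delta_j|\le R$ at that time. Let $\varrho_i$ be the supremum of the proportion of bad times in intervals of length at least $Be^{s_i}$, and put $\varrho_{n+1}=1$. By subdivision, $\varrho_i$ can be computed using only intervals $U$ with $Be^{s_i}\le|U|\le2Be^{s_i}$.

By Proposition 9(b), such an interval contains a time at which $|\Delta_j|\ge e^{h_j(s_i)}/(3B)$. By Proposition 9(a), it then contains a subinterval of length $e^{s_i-r}$ on which
$$|\Delta_j|\ge e^{h_j(s_i)}/(6B)>R.$$

Remove the middle third of this subinterval. The removed part contains no bad time and is at least a proportion $\beta_*$ of $U$. If $i<n$, both remaining pieces of $U$ have length at least $e^{s_i-r}/3\ge Be^{s_{i+1}}$. Hence $\varrho_i\le(1-\beta_*)\varrho_{i+1}$ for all $i\le n$. Since $T\ge Be^{s_1}$, the lemma follows. ∎

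## 7. Proof of Theorem 1

By convexity, $\sigma_+^2=\max(\Sigma_{11},\Sigma_{22})$. The bounds on $\sigma_\pm$ thus follow from Theorem 2. Throughout this section, $t=\log T$.

**Proof of (A).** By Corollary 10,
$$\log M(T)-\tfrac23t=\max(u_1(t),u_2(t))+O(\log t).$$
The maximum of $\max(x_1,x_2)$ on $\mathcal E$ is $\sigma_+$. By the minimax theorem, its minimum is
$$\max_{0\le s\le1}\ \min_{x\in\mathcal E}\big(sx_1+(1-s)x_2\big)=-\sigma_-.$$
Both values are attained at extreme points, because $\mathcal E$ is either a nondegenerate ellipse or a diagonal segment. Proposition 7 now gives both assertions with $M(T)$ in the numerator.

It remains to replace $M(T)$ by $|\Delta(T)|$ in the limsup. For $0<\sigma<\sigma_+$, put
$$\Psi(T)=T^{2/3}\exp\big(\sigma\sqrt{2\log T\log\log\log T}\big).$$
This function is eventually increasing. There are arbitrarily large $T$ for which some $s\le T$ satisfies $|\Delta(s)|\ge\Psi(T)$. The speed is one, so $s\ge\Psi(T)\to\infty$. Thus $|\Delta(s)|\ge\Psi(s)$ for arbitrarily large $s$. The opposite bound follows from $|\Delta|\le M$.

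**Proof of (B).** The assertion for $M_j$ follows from Corollary 10 and Proposition 7.

For uniform $s\in[0,T]$, we show that $\log|\Delta_j(s)|-h_j(t)$ is bounded in probability as $T\to\infty$. By absolute continuity we may take $\theta$ uniform. The upper bound follows from Proposition 9(a) and Lemma 8.

For the lower bound, fix $\varepsilon>0$. Choose $K_*$ so that $\mathbb P(K(r)>K_*)\le\varepsilon$ for all $r$. Then choose $n$ with $(1-\beta_*)^n\le\varepsilon$.

By Markov's inequality, with probability at least $1-2\varepsilon$, at least $n$ of the scales $t-i\Lambda$, $1\le i\le2n$, satisfy $K\le K_*$. Since $h_j$ is Lipschitz, there is a constant $A=A(\varepsilon)$ such that $h_j\ge h_j(t)-A+\Lambda$ at all these scales.

Apply Lemma 11 with $R=e^{h_j(t)-A}$, which is at least $1$ with probability tending to one. We get
$$\limsup_{T\to\infty}\operatorname{Prob}\big(\log|\Delta_j(s)|\le h_j(t)-A\big)\le3\varepsilon.$$
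Proposition 7 completes the proof.

**Proof of (C).** Fix a typical $\theta$, and put $R=T^{2/3-\varepsilon}$. By Lemma 8, choose $K_*$ so that $\{s:K(s)>K_*\}$ has upper density less than $\varepsilon/4$.

For large $t$, the set of $s\in[(1-\varepsilon)t,\,t-\Lambda]$ with $K(s)\le K_*$ has measure at least $\varepsilon t/2$. It therefore contains at least $\varepsilon t/(4\Lambda)$ points that are $\Lambda$-separated. At each of them,
$$h_j(s)\ge\tfrac23(1-\varepsilon)t-o(t)\ge\log R+\Lambda.$$
Lemma 11 gives the stated bound, with $\delta=\beta_*\varepsilon/(4\Lambda)$.

In particular, each set $\{s:|\Delta(s)|\le s^{2/3-\varepsilon}\}$ has density zero. A diagonal argument over $\varepsilon\to0$, together with the upper bound in (A), gives the limit outside a single set of density zero. ∎
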